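\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[parfill]{parskip}
\usepackage{fullpage}
\usepackage[linktocpage=true]{hyperref}

\newtheorem*{thmMain}{Theorem \ref{thm:main}}
\newtheorem*{corDim}{Corollary \ref{cor:dimension}}
\newtheorem*{corDense}{Corollary \ref{cor:dense}}
\newtheorem*{corSpecial}{Corollary \ref{cor:special}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
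\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Op}{\mathrm O^{+}}

\begin{document}

\title[fg maximal subgroups of hyperbolic lattices]{On finitely generated maximal subgroups of arithmetic hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Margulis and Soifer, every lattice in $\Isom(\HH^n)$ has maximal subgroups of infinite index. For $n=2$ and $n=3$ none of them is finitely generated.

We show that this changes in dimension four. For every $n\geq 4$, the group $\Op(n,1;\Z)$ has a finitely generated maximal subgroup of infinite index. So does every arithmetic lattice of simplest type that consists of matrices over its field of definition, and in particular every arithmetic lattice in even dimension $n\geq 4$.

It follows that each of these lattices has a proper finitely generated subgroup that maps onto all of its finite quotients.
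\end{abstract}

\maketitle

\section{Introduction}

Margulis and Soifer proved in \cite{MS} that a finitely generated linear group has a maximal subgroup of infinite index unless it is virtually solvable. Their subgroups come from Zorn's lemma, which gives no control on the number of generators. Whether such a subgroup of $\mathrm{SL}_n(\Z)$, $n\geq 3$, can be finitely generated is a long-standing question (see the survey \cite{GGS}), and the same question makes sense for any lattice in a simple Lie group.

The answers obtained so far for lattices are negative. For $\mathrm{PSL}_2(\R)$ this follows from Scott's separability theorem \cite{Scott}, and for $\mathrm{PSL}_2(\mathbb C)$ it is a theorem of Glasner, Souto and Storm \cite{GSS}. The purpose of this note is to give a positive answer for the isometry group of real hyperbolic space $\HH^n$, for every $n\geq4$.

Let $k\subset\R$ be a totally real number field with ring of integers $\cO_k$. Let $q$ be a quadratic form over $k$ that has signature $(n,1)$ and whose other Galois conjugates are positive definite. We identify $\Isom(\HH^n)$ with the group $\Op(q,\R)$ of isometries of $q$ that preserve the two sheets of the hyperboloid. A subgroup commensurable with $\Op(q,\cO_k)$ is an arithmetic lattice \emph{of simplest type}. We call it \emph{rational} if it is contained in $\Op(q,k)$. For instance, $\Op(n,1;\Z)$ and all its finite index subgroups are rational.

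\begin{thmMain}
Let $n\geq 4$ and let $\Gamma<\Isom(\HH^n)$ be a rational lattice of simplest type. Then $\Gamma$ has a finitely generated maximal subgroup of infinite index.
\end{thmMain}

Both uniform and non-uniform lattices are allowed. The theorem applies to $\Gamma$ itself, even when $\Gamma$ has torsion or admits no splitting.

To our knowledge, these are the first lattices in a simple Lie group that are known to have such a subgroup. Outside this class examples are easy to produce from a finitely presented infinite simple group $S$. The fibre product over $S$ is one in a direct product of two free groups, and the Rips construction transfers it to a hyperbolic group. For lattices in $\Isom(\HH^n)$ we know of no substitute for these constructions.

The bound on the dimension is sharp, and in even dimensions rationality is automatic. This gives a complete answer for two natural families.

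\begin{corDim}
Let $n\geq2$. Let $\Gamma$ be a finite index subgroup of $\Op(n,1;\Z)$ or, if $n$ is even, any arithmetic lattice in $\Isom(\HH^n)$. Then $\Gamma$ has a finitely generated maximal subgroup of infinite index if and only if $n\geq4$.
\end{corDim}

The closest earlier work concerns separability. Recall that a subgroup is \emph{separable} if it is an intersection of finite index subgroups. Bergeron, Haglund and Wise showed that geometrically finite subgroups of lattices of simplest type are separable \cite{BHW}. Sun showed that in dimension at least four these lattices also have finitely generated subgroups that are not separable \cite{Sun1,Sun2}. His examples lie in amalgams of $3$-manifold groups inside the lattice.

A stronger failure is that of the \emph{engulfing property} studied by Long \cite{Long}, which asks that every proper finitely generated subgroup lie in a proper subgroup of finite index. Engulfing fails for some graph manifold groups by work of Niblo and Wise \cite{NW}, and for arithmetic groups of higher rank such as $\mathrm{SL}_n(\Z)$, $n\geq3$, by work of Soifer and Venkataramana \cite{SV}. We strengthen Sun's theorem for rational lattices as follows.

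\begin{corDense}
Let $n\geq4$ and let $\Gamma<\Isom(\HH^n)$ be a rational lattice of simplest type. Then $\Gamma$ has a finitely generated torsion-free subgroup of infinite index that maps onto every finite quotient of $\Gamma$.
\end{corDense}

If one is willing to pass to a finite index subgroup, the method also reaches non-arithmetic lattices, including every cocompact reflection group in dimension at least four.

\begin{corSpecial}
Let $n\geq4$ and let $\Gamma<\Isom(\HH^n)$ be a cocompact lattice that is virtually compact special. Suppose that the stabiliser of some hyperplane acts cocompactly on it. Then a finite index subgroup of $\Gamma$ has a finitely generated maximal subgroup of infinite index.
\end{corSpecial}

Our starting point is the argument by which Casals-Ruiz and Lopez de Gamiz Zearra describe the finitely generated normal subgroups of right-angled Artin groups \cite{CL}. They observe that such a subgroup acts on certain Bass--Serre trees with finite quotient, so that each edge group has finitely many orbits on its cosets. They then bring in the generators that commute with the edge groups, and conclude that the quotient is virtually abelian.

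We use the same two observations to build subgroups. The edge groups are stabilisers of hyperplanes. We make them act with finitely many orbits on two copies of $\Z$, which forces the point stabilisers to be finitely generated. A stable letter may then act by any permutation that commutes with its edge group, and we choose these permutations so that the action is primitive. This deals with a finite index subgroup of $\Gamma$. To return to $\Gamma$ we use a second supply of elements that commute with edge groups, namely the reflections in $\Op(q,k)$.

Several other ideas are borrowed. Gluing fibres whose periods do not match goes back to Rubinstein and Wang \cite{RW}, and it underlies \cite{NW,Sun1,Sun2}. Kazachkov has recently used gluings of lines along arithmetic progressions to study the membership problem in right-angled Artin groups \cite{Kaz}. Embedding hypersurfaces by means of congruences is due to Millson \cite{Millson}. Our fibres come from Kielak's theorem \cite{Kielak}, and this is the only place where $n\geq4$ is needed: a lattice in $\Isom(\HH^{n-1})$ then has vanishing first $L^2$-Betti number.

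Our methods say nothing about $\mathrm{SL}_n(\Z)$. They also leave out some hyperbolic lattices. When $n$ is odd, a lattice of simplest type need not be rational, and then we only reach its finite index subgroup $\Gamma\cap\Op(q,k)$. We therefore ask:

\begin{question}
Does every lattice in $\Isom(\HH^n)$, $n\geq4$, have a finitely generated maximal subgroup of infinite index?
\end{question}

We have no information on the relations of the subgroups that we construct, which suggests a second question.

\begin{question}
Can a maximal subgroup of infinite index in a lattice of $\Isom(\HH^n)$ be finitely presented?
\end{question}

\section{Hyperbolic lattices}

All groups act on the left, and $G_x$ denotes the stabiliser of $x$ in $G$. We start with the link between finite generation and double cosets. Part (1) of the next lemma is the step used in \cite{CL}, and part (2) is its converse.

\begin{lemma}\label{lem:tree}
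Let $G$ act on a tree without inversions and with finitely many orbits of edges, and let $P\leq G$.
\begin{enumerate}[(1)]
\item If $P$ is finitely generated and preserves no proper subtree, then $P\backslash G/G_e$ is finite for every edge $e$.
\item If $P\backslash G/G_e$ is finite for every edge $e$ and $P_v$ is finitely generated for every vertex $v$, then $P$ is finitely generated.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $P\backslash G/G_e$ parametrises the $P$-orbits in $Ge$. In (1) the quotient of the tree by $P$ is finite by \cite[Proposition 7.9]{Bass}. In (2), $P$ is the fundamental group of a finite graph of groups, so it is generated by finitely many vertex stabilisers and finitely many stable letters.
\end{proof}

\begin{definition}\label{def:walls}
Let $G<\Isom(\HH^n)$ be a torsion-free lattice. A finite non-empty set $\cW$ of hyperplanes is a \emph{wall system} for $G$ if:
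\begin{enumerate}[(i)]
\item the members of $\cW$ have pairwise disjoint spheres at infinity and lie in distinct $G$-orbits;
\item the family $G\cW$ is locally finite, and distinct members of it are disjoint in $\HH^n$;
\item for $W\in\cW$, the group $G_W$ preserves both sides of $W$ and is a lattice in $\Isom(W)$.
\end{enumerate}
The members of $G\cW$ are the \emph{walls}, and the components of the complement of their union are the \emph{chambers}. The \emph{dual tree} has the chambers as vertices and the walls as edges.
\end{definition}

The group $G$ acts on the dual tree without inversions and with finitely many orbits of edges. Since $G$ and the edge groups are finitely generated, so are the vertex groups. A subgroup whose limit set is the whole sphere preserves no proper subtree, because the chambers of a proper subtree all lie on one side of some wall.

\begin{remark}\label{rem:subtree}
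Let $H\leq G$ have finite index. Then $\cW$ is a wall system for $H$. Suppose that $\mathcal F'\subset\mathcal F$ are $H$-invariant subfamilies of $G\cW$ and that $U$ is a chamber of $\mathcal F'$. The chambers and walls of $\mathcal F$ contained in $U$ form a tree. An element of $H$ that takes one of them to another preserves $U$. So $H_U$ acts on this tree with finitely many orbits of edges, and with the same stabilisers as $H$.
\end{remark}

We say that a lattice $G$ \emph{has retractions} if every geometrically finite subgroup is a retract of a finite index subgroup of $G$. This property passes to finite index subgroups. Since $G$ is residually finite, it implies that geometrically finite subgroups are separable.

\begin{lemma}\label{lem:onechamber}
Let $G$ have retractions and let $\cW$ be a wall system for $G$. There is a finite index subgroup $G_1\leq G$ such that every finite index normal subgroup $H$ of $G$ with $H\leq G_1$ acts transitively on the chambers of $H\cW$.
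\end{lemma}

\begin{proof}
Let $W\in\cW$ and let $v$ be one of the two chambers of $G\cW$ adjacent to $W$. We claim that $G_v\neq G_W$. Otherwise every wall $W'$ of $v$ satisfies $G_{W'}\leq G_W$, and comparing limit sets gives $W'=W$. Then $v$ is a half-space that meets no wall, which is impossible because $G$ has full limit set.

Choose $a\in G_v\setminus G_W$ for each such pair $(W,v)$. By separability there is a finite index normal subgroup $G_1$ with $a\notin G_1G_W$ for all these choices.

Let $H$ be as in the statement and let $\mathcal G$ be the quotient by $H$ of the dual tree of $G\cW$. For $W\in\cW$, let $\mathcal G_W$ be the subgraph formed by the images of the edges in $GW$. The group $G/H$ is transitive on the edges of $\mathcal G_W$, and the choice of $G_1$ ensures that $\mathcal G_W$ has no vertex of valence one. So the finite graph $\mathcal G_W$ contains a cycle, and by transitivity each of its edges lies on a cycle in $\mathcal G_W$.

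The subgraphs $\mathcal G_W$ have no edges in common. Hence $\mathcal G$ remains connected when the images of the edges $W\in\cW$ are removed. The components of the remaining graph correspond to the $H$-orbits of chambers of $H\cW$.
\end{proof}

We now recall Kielak's theorem. The class of RFRS groups was introduced by Agol \cite{Agol1}. It is closed under taking subgroups, and its members are torsion-free. If $G$ is RFRS, then $\Q G$ embeds in its Linnell skew field $\cD(G)$, and $H_p(K;\cD(G))$ has dimension $b_p^{(2)}(K)$ for every $K\leq G$.

For a homomorphism $\psi\colon H\to\R$, the Novikov ring $\widehat{\Q H}^{\psi}$ consists of the formal sums of elements of $H$ with rational coefficients whose support meets each set $\psi^{-1}(-\infty,t]$ in a finite set. By the theorems of Bieri--Neumann--Strebel and Sikorav, in the form used in \cite{Kielak}, a non-zero homomorphism $\psi\colon K\to\Z$ from a finitely generated group has finitely generated kernel if and only if $H_1(K;\widehat{\Q K}^{\pm\psi})=0$ for both signs. Moreover, the non-zero homomorphisms with finitely generated kernel form an open subset of $\operatorname{Hom}(K,\Q)$ \cite{BNS}.

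\begin{theorem}[{\cite[Theorem 5.2]{Kielak}}]\label{thm:kielak}
Let $G$ be a finitely generated RFRS group. Let $C_\bullet$ be a chain complex of free $\Q G$-modules such that $C_p$ is finitely generated and $H_p(\cD(G)\otimes_{\Q G}C_\bullet)=0$ for $p\leq1$. Then there are a finite index subgroup $H\leq G$ and a non-empty open subset of $H^1(H;\R)$, invariant under multiplication by non-zero scalars, every element $\psi$ of which satisfies $H_p(\widehat{\Q H}^{\psi}\otimes_{\Q H}C_\bullet)=0$ for $p\leq1$.
\end{theorem}

Applied to induced complexes, this theorem fibres all the chambers at once.

\begin{lemma}\label{lem:fibre}
Let $n\geq4$ and let $\cW$ be a wall system for an RFRS lattice $G<\Isom(\HH^n)$. There are a finite index subgroup $H_0\leq G$ and a homomorphism $\chi\colon H_0\to\Z$ such that $\ker\chi\cap G_v$ is finitely generated for every chamber $v$ of $G\cW$, and $\chi(H_0\cap G_e)\neq0$ for every wall $e$ of $G\cW$.
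\end{lemma}

\begin{proof}
Lattices in $\Isom(\HH^m)$ have vanishing first $L^2$-Betti number for $m\geq3$ (see \cite{Luck,Gaboriau}). This applies to $G$ and to the edge groups. The Mayer--Vietoris sequence
\[
\bigoplus_e H_1(G_e;\cD(G))\longrightarrow\bigoplus_v H_1(G_v;\cD(G))\longrightarrow H_1(G;\cD(G))
\]
then shows that $H_1(G_v;\cD(G))=0$ for every $v$. Also $H_0(K;\cD(G))=0$ for every non-trivial subgroup $K$, because $1-g$ is invertible in $\cD(G)$ for $g\neq1$.

Let $\mathcal K$ consist of $G$ and of the stabilisers of representatives of the orbits of chambers. For $K\in\mathcal K$ choose a free resolution $F^K_\bullet$ of $\Q$ over $\Q K$ that is finitely generated in degrees $0$ and $1$. The complex
\[
C_\bullet=\bigoplus_{K\in\mathcal K}\Q G\otimes_{\Q K}F^K_\bullet
\]
satisfies the hypotheses of Theorem \ref{thm:kielak}. Let $H_0$ be the resulting subgroup, and let $\chi$ be an integral point of the resulting open set.

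Fix $K\in\mathcal K$ and $x\in G$, and put $K'=H_0\cap xKx^{-1}$. By the double coset formula, the restriction of $C_\bullet$ to $H_0$ has a direct summand induced from a free resolution of $\Q$ over $\Q K'$. Hence $H_p(K';\widehat{\Q H_0}^{\pm\chi})=0$ for $p\leq1$. Splitting a formal sum into its parts supported on $K'$ and on $H_0\setminus K'$ shows that $\widehat{\Q K'}^{\pm\chi}$ is a direct summand of $\widehat{\Q H_0}^{\pm\chi}$ as a right $\Q K'$-module. Therefore
\[
H_p(K';\widehat{\Q K'}^{\pm\chi})=0\qquad(p\leq1).
\]
The case $p=0$ shows that $\chi|_{K'}\neq0$, since $H_0(K';\Q K')=\Q$. The case $p=1$ then shows that $\ker\chi\cap K'$ is finitely generated. This proves the first assertion.

Taking $K=G$, we see that $N=\ker\chi$ is a finitely generated non-trivial normal subgroup of the lattice $H_0$. It has full limit set, so it preserves no proper subtree of the dual tree. By Lemma \ref{lem:tree}(1), the subgroup $N(H_0\cap G_e)$ has finite index in $H_0$. Thus $\chi(H_0\cap G_e)\neq0$.
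\end{proof}

The next lemma lets us change the period of $\chi$ on one wall and keep it on another.

\begin{lemma}\label{lem:eta}
Let $G$ have retractions, let $S_1,S_2$ be distinct members of a wall system for $G$, and let $\chi\colon G\to\Z$ be a homomorphism. There are a finite index subgroup $G'\leq G$ and a homomorphism $\eta\colon G'\to\Z$ with $\eta=\chi$ on $G'_{S_1}$ and $\eta=0$ on $G'_{S_2}$.
\end{lemma}

\begin{proof}
Let $o_i\in S_i$ be the endpoints of the common perpendicular of $S_1$ and $S_2$. Its perpendicular bisector bounds two closed half-spaces $D_1\supset S_1$ and $D_2\supset S_2$. The orthogonal projection of $D_{3-i}$ to $S_i$ is bounded.

For a finite index subgroup $C_i\leq G_{S_i}$, the Dirichlet polyhedron of $C_i$ centred at $o_i$ is the preimage under this projection of its Dirichlet polyhedron in $S_i$, so it has finitely many sides. By residual finiteness we can choose $C_i$ so that this polyhedron contains a metric neighbourhood of $D_{3-i}$. By Klein's combination theorem, $R=\langle C_1,C_2\rangle$ is the free product $C_1\ast C_2$, and the intersection of the two polyhedra is a fundamental polyhedron for $R$. Hence $R$ is geometrically finite (see \cite{Bowditch}).

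Let $G'$ be a finite index subgroup that retracts onto $R$. Define $\eta$ by composing the retraction with the homomorphism $R\to\Z$ that equals $\chi$ on $C_1$ and $0$ on $C_2$. The required equalities hold on finite index subgroups of $G'_{S_1}$ and $G'_{S_2}$. As $\Z$ is torsion-free, they hold on the whole groups.
\end{proof}

We next describe the permutations that will give a primitive action. Let $\Omega=\Z\sqcup\Z'$, where $\Z'=\{x'\mid x\in\Z\}$ is a second copy of $\Z$. Let $\ell\geq5$ be a prime, and let $a_1,a_2,b_1,b_2$ be positive integers such that
\begin{equation}\label{eq:ell}
\ell\nmid a_1a_2b_1\qquad\text{and}\qquad b_2=\ell d\ \text{ for some integer } d.
\end{equation}
Define two involutions of $\Omega$ by the following exchanges, where $j$ ranges over $\Z$ and all other points are fixed:
\begin{align*}
\tau_1&\colon\quad a_1j\leftrightarrow(b_1j)',\\
\tau_2&\colon\quad a_2j\leftrightarrow(b_2j)',\qquad (2d+b_2j)'\leftrightarrow(2d+1+b_2j)'.
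\end{align*}
The residues $0$, $d$, $2d$ and $2d+1$ are distinct modulo $b_2$. So $\tau_2$ is well defined and fixes every point $(d+b_2j)'$. Note that $\tau_i$ commutes with the permutation that adds $a_i$ on $\Z$ and $b_i$ on $\Z'$.

\begin{lemma}\label{lem:primitive}
Let $B$ act on $\Omega$. Suppose that $B$ contains elements $t_1,t_2$ acting as $\tau_1,\tau_2$, and a subgroup $A$ acting by
\[
a\cdot x=x+\alpha(a),\qquad a\cdot x'=(x+\beta(a))',
\]
where $\alpha,\beta\colon A\to\Z$ are epimorphisms with different kernels. Then $B$ is transitive, and every equivariant map from $\Omega$ to a $B$-set is injective or constant.
\end{lemma}

\begin{proof}
The group $A$ is transitive on $\Z$ and on $\Z'$, and $t_1$ exchanges $0$ and $0'$. So $B$ is transitive.

Let $F$ be an equivariant map. By $A$-equivariance there are integers $m,m'\geq0$ such that $F(x)=F(y)$ if and only if $x-y\in m\Z$, and $F(x')=F(y')$ if and only if $x-y\in m'\Z$. Applying $t_i$ to the pair $0$, $a_ij$ gives
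\begin{equation}\label{eq:periods}
a_ij\in m\Z\iff b_ij\in m'\Z\qquad(j\in\Z,\ i=1,2).
\end{equation}
In particular $m=0$ if and only if $m'=0$. In that case $F$ is injective. Indeed, a point in both $F(\Z)$ and $F(\Z')$ would have stabiliser in $A$ equal to both $\ker\alpha$ and $\ker\beta$.

Suppose that $m,m'>0$. Then \eqref{eq:periods} says that $m/\gcd(m,a_i)=m'/\gcd(m',b_i)$. Let $\mu$ and $\mu'$ be the $\ell$-adic valuations of $m$ and $m'$. By \eqref{eq:ell}, the equation for $i=1$ gives $\mu=\mu'$, and the equation for $i=2$ gives $\mu\leq\max(\mu'-1,0)$. So $\ell\nmid m'$, and hence $\gcd(m',b_2)$ divides $d$.

It follows that $2d\equiv d+b_2j\pmod{m'}$ for some $j$. Since $t_2$ fixes $(d+b_2j)'$, it fixes $F((2d)')$. But $t_2$ sends $(2d)'$ to $(2d+1)'$, so $m'=1$. Thus $F(\Z')$ is a single point $y$, fixed by $A$ and by $t_2$. Finally $F(0)=t_2F(0')=y$, so $F(\Z)=Ay=\{y\}$.
\end{proof}

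Putting these lemmas together, we obtain the action on which everything else is built.

\begin{proposition}\label{prop:action}
Let $n\geq4$ and let $G<\Isom(\HH^n)$ be an RFRS lattice that has retractions. Let $\cW=\{S_1,S_2\}\sqcup\cT$ be a wall system for $G$, where $\cT$ may be empty. There are a finite index subgroup $H\leq G$ and an action of $H$ on an infinite set $\Omega$ with the following properties.
\begin{enumerate}[(a)]
\item $H$ is transitive on the chambers of $H\cT$.
\item For every chamber $U$ of $H\cT$, the group $H_U$ is transitive on $\Omega$ and has finitely generated point stabilisers. Every equivariant map from $\Omega$ to an $H_U$-set is injective or constant.
\item For every $T\in\cT$, the group $H_T$ has finitely many orbits on $\Omega$. There are at least two of them, and all of them are infinite.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $H_0$ and $\chi$ from Lemma \ref{lem:fibre}, and apply Lemma \ref{lem:eta} to $H_0$ to obtain $\eta$. By Lemma \ref{lem:onechamber} there is a finite index subgroup $H$, on which both $\chi$ and $\eta$ are defined, that is transitive on the chambers of $H\cW$. This gives (a).

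Let $U_0$ be a chamber of $H\cW$ and put $A=H_{U_0}$. By Bass--Serre theory, $H$ is a multiple HNN extension of $A$ with one stable letter $t_W$ for each $W\in\cW$. The chamber $t_WU_0$ is adjacent to $U_0$ along a translate of $W$, whose stabiliser we denote by $C_W\leq A$. The relations have the form $t_W^{-1}ct_W=\theta_W(c)$ for $c\in C_W$, with $\theta_W(c)\in A$. We write $t_i$ and $C_i$ when $W=S_i$.

Let $A$ act on the tree formed by the chambers and walls of $G\cW$ inside $U_0$, as in Remark \ref{rem:subtree}. The homomorphism $\chi$ is non-zero on every edge stabiliser and has finitely generated kernel on every vertex stabiliser. By Lemma \ref{lem:tree}(2), the kernel of $\chi|_A$ is finitely generated.

Write $\chi(A)=s\Z$ and $\chi(C_i)=sa_i\Z$ with $s,a_1,a_2>0$. Choose a prime $\ell\geq5$ that does not divide $sa_1a_2$, and put
\[
\chi'=\ell\chi+\eta .
\]
We take $\ell$ so large that $\chi'$ is non-zero on every $C_W$ and has finitely generated kernel on $A$. This is possible by openness, because $\chi'/\ell$ tends to $\chi$. We have
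\[
\chi'=(\ell+1)\chi\ \text{ on }C_1,\qquad \chi'=\ell\chi\ \text{ on }C_2 .
\]
Write $\chi'(A)=s'\Z$ with $s'>0$, and set
\[
\alpha=\frac{\chi|_A}{s},\qquad\beta=\frac{\chi'|_A}{s'},\qquad b_1=\frac{(\ell+1)sa_1}{s'},\qquad b_2=\frac{\ell sa_2}{s'} .
\]
Then $(\alpha,\beta)$ maps $C_i$ onto the subgroup of $\Z^2$ generated by $(a_i,b_i)$. In particular $b_1$ and $b_2$ are integers. Since $s'$ divides $(\ell+1)sa_1$, it is prime to $\ell$, and so \eqref{eq:ell} holds. As $b_1/a_1\neq b_2/a_2$, the epimorphisms $\alpha$ and $\beta$ have different kernels.

Let $A$ act on $\Omega=\Z\sqcup\Z'$ through $\alpha$ and $\beta$. Since $\chi$ and $\chi'$ are defined on all of $H$, the elements $c$ and $\theta_W(c)$ act in the same way. So the action extends to $H$ whenever each $t_W$ is sent to a permutation that commutes with the action of $C_W$. We let $t_i$ act as $\tau_i$ for $i=1,2$, and we let $t_T$ act trivially for $T\in\cT$.

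Each $C_W$ preserves $\Z$ and $\Z'$, and acts on both by a non-trivial group of translations. So it has finitely many orbits, at least two, all infinite. Since $H_W$ is conjugate to $C_W$, this proves (c).

By (a), it is enough to prove (b) for the chamber $U$ of $H\cT$ that contains $U_0$. The group $H_U$ contains $A$, $t_1$ and $t_2$, so Lemma \ref{lem:primitive} applies to it. Let $H_U$ act on the tree formed by the chambers and walls of $H\cW$ inside $U$. The edge stabilisers have finitely many orbits on $\Omega$. The stabiliser of a point of $\Omega$ meets each vertex stabiliser in a conjugate of $\ker\alpha$ or of $\ker\beta$. It is therefore finitely generated, by Lemma \ref{lem:tree}(2).
\end{proof}

We turn to arithmetic lattices. Fix $k$ and $q$ as in the introduction, and write $q(u)=\langle u,u\rangle$. After scaling $q$ by a positive integer, we may assume that $\langle\cdot,\cdot\rangle$ takes values in $\cO_k$ on $\cO_k^{n+1}$.

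A hyperplane is \emph{rational} if it is $u^\perp$ for some $u\in\cO_k^{n+1}$ with $q(u)>0$. We use the following standard facts (see \cite{VS}). Rational hyperplanes are dense among all hyperplanes, and the reflections in them belong to $\Op(q,k)$. The group $\Op(q,k)$ permutes the rational hyperplanes and commensurates $\Op(q,\cO_k)$. Under a rational lattice, a rational hyperplane has a locally finite orbit, and its stabiliser acts on it as a lattice.

\begin{theorem}[\cite{BHW}]\label{thm:bhw}
An arithmetic lattice of simplest type has a finite index subgroup that has retractions and embeds in a right-angled Coxeter group.
\end{theorem}

By \cite{Agol1}, the finite index subgroup in this theorem can be taken to be RFRS.

\begin{lemma}\label{lem:reflections}
Let $\Gamma$ be a rational lattice of simplest type. There are rational hyperplanes $S_1,S_2,T_0,T_1,\dots,T_r$ that form a wall system for some finite index subgroup of $\Gamma$, and such that $\Gamma$ is contained in the group generated by the reflections in $T_1,\dots,T_r$.
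\end{lemma}

\begin{proof}
Let $\gamma\in\Op(q,k)$ and let $e\in k^{n+1}$ satisfy $q(e)<0$. If $\gamma e\neq e$, then $q(\gamma e-e)>0$, and the reflection in $(\gamma e-e)^\perp$ takes $\gamma e$ to $e$. The form $q$ is positive definite on $e^\perp$, so by the Cartan--Dieudonn\'e theorem the stabiliser of $e$ is generated by reflections in rational hyperplanes. Hence $\gamma$ is a product of such reflections. As $\Gamma$ is finitely generated, it lies in the group generated by the reflections in finitely many rational hyperplanes $R_1,\dots,R_p$.

Choose pairwise disjoint closed round balls $B_1,\dots,B_{p+3}$ in the sphere at infinity, bounded by rational hyperplanes $R_1',\dots,R_{p+3}'$, such that $B_j$ misses $\partial R_j$ for $j\leq p$. Let $\sigma_j$ be the reflection in $R_j'$. Then $\sigma_j(\partial R_j)$ lies in the interior of $B_j$, and the reflection in $R_j$ lies in the group generated by the reflections in $R_j'$ and $\sigma_jR_j$. Let $T_1,\dots,T_r$ be the hyperplanes $R_j'$ and $\sigma_jR_j$ for $j\leq p$. Let $S_1,S_2,T_0$ be the three remaining $R_j'$. All these hyperplanes have pairwise disjoint spheres at infinity.

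Fix a normal vector in $\cO_k^{n+1}$ for each of them, and let $u,u'$ be two of these vectors, possibly equal. Let $g$ lie in the principal congruence subgroup of level $m\in\mathbb N$. Then $\langle gu,u'\rangle-\langle u,u'\rangle$ lies in $m\cO_k$, and its other Galois conjugates are bounded independently of $g$ and $m$. If it is non-zero, its norm has absolute value at least $m^{[k:\Q]}$. So for large $m$ and every such $g$,
\[
\langle gu,u'\rangle=\langle u,u'\rangle\qquad\text{or}\qquad\langle gu,u'\rangle^2>q(u)q(u').
\]
If $u\neq u'$, the inequality holds in both cases, so $gu^\perp$ and $u'^\perp$ are disjoint. If $u=u'$, then either $gu=u$, or $gu^\perp$ and $u^\perp$ are disjoint in $\HH^n$. Thus our hyperplanes form a wall system for any torsion-free finite index subgroup of $\Gamma$ that lies in this congruence subgroup.
\end{proof}

We are ready for the main theorem, which we state in a more precise form.

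\begin{theorem}\label{thm:main}
Let $n\geq4$ and let $\Gamma<\Isom(\HH^n)$ be a rational lattice of simplest type. There are a finitely generated torsion-free subgroup $P<\Gamma$ of infinite index and a constant $D$ such that $[Q:P]\leq D$ for every proper subgroup $Q$ of $\Gamma$ that contains $P$. In particular, $\Gamma$ has a finitely generated maximal subgroup of infinite index.
\end{theorem}

\begin{proof}
Take the hyperplanes of Lemma \ref{lem:reflections} and put $\cT=\{T_0,\dots,T_r\}$. Let $\rho_i$ be the reflection in $T_i$ for $i\geq1$, and let $\rho_0=1$. In every case $\rho_i^2=1$, the element $\rho_i$ fixes $T_i$ pointwise, and it commutes with every isometry that preserves $T_i$.

Write each element of a finite generating set of $\Gamma$ as a word in $\rho_1,\dots,\rho_r$. Let $V$ be the finite set of cosets $\Gamma g$, where $g$ runs over the prefixes of these words, including the empty one.

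By Theorem \ref{thm:bhw} and Lemma \ref{lem:reflections}, there is an RFRS finite index subgroup $G\leq\Gamma$ that has retractions and for which $\{S_1,S_2\}\sqcup\cT$ is a wall system. Since $\Op(q,k)$ commensurates $\Gamma$, we may also assume that $gGg^{-1}\leq\Gamma$ whenever $\Gamma g\in V$. Let $H$ and $\Omega$ be given by Proposition \ref{prop:action}, and fix $\omega_0\in\Omega$.

\emph{Step 1: a hyperbolic manifold with transition maps in $\Gamma$.}
Let $X_0=H\backslash(\Omega\times\HH^n)$. This is a complete hyperbolic manifold of infinite volume. Write $[\omega,p]$ for its points, and let $\lambda_{\omega,p}$ be the germ at $[\omega,p]$ of the local inverse of $p'\mapsto[\omega,p']$ near $p$. Then $\lambda_{h\omega,hp}=h\lambda_{\omega,p}$ for $h\in H$.

Let $E_i$ be the image of $\{\omega_0\}\times T_i$. The $E_i$ are pairwise disjoint, properly embedded, two-sided totally geodesic hypersurfaces. Cut $X_0$ along them to obtain $\widehat X$. Its boundary components are $E_i^+$ and $E_i^-$, corresponding to the two sides of $T_i$.

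For each $(v,\varepsilon)\in V\times\Z/2$ take a copy $\widehat X_{v,\varepsilon}$ of $\widehat X$, which we call a \emph{sheet}. Equip it with the charts $g\lambda_{\omega,p}$, where $g$ ranges over the coset $v$. Two such charts at the same point differ by an element $g'hg^{-1}$ with $g,g'\in v$ and $h\in H$, and this element lies in $\Gamma$.

We glue the boundary components in pairs, always by the identity map of $E_i$, according to the following rules.
\begin{itemize}
\item If $i\geq1$ and $v\rho_i\in V$, glue $E_i^\pm\subset\widehat X_{v,\varepsilon}$ to $E_i^\pm\subset\widehat X_{v\rho_i,\varepsilon+1}$.
\item If $i\geq1$ and $v\rho_i\notin V$, glue $E_i^+\subset\widehat X_{v,\varepsilon}$ back to $E_i^-\subset\widehat X_{v,\varepsilon}$.
\item Glue $E_0^\pm\subset\widehat X_{v,\varepsilon}$ to $E_0^\mp\subset\widehat X_{v,\varepsilon+1}$.
\end{itemize}
Call the result $X$. Along a seam of the second kind we keep the original charts.

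Consider a seam of the first or third kind, and let $g\in v$, $\omega\in H_{T_i}\omega_0$ and $p\in T_i$. The chart $g\lambda_{\omega,p}$ on $\widehat X_{v,\varepsilon}$ and the chart $g\rho_i\lambda_{\omega,p}$ on $\widehat X_{v\rho_i,\varepsilon+1}$ agree on the seam and map to opposite sides of $gT_i$. So together they form a chart of $X$. If we replace $g$ by $g'\in v$ and $(\omega,p)$ by $(c\omega,cp)$ with $c\in H_{T_i}$, then both halves are composed with the same element $g'cg^{-1}\in\Gamma$, because $c$ commutes with $\rho_i$. Thus $X$ is a hyperbolic manifold with an atlas whose transition maps lie in $\Gamma$.

\emph{Step 2: the subgroup $P$.}
Cut $X_0$ along the whole image of $\Omega\times H\cT$. By Proposition \ref{prop:action}(c) this image has finitely many components. By (a) and (b) its complement is $H_U\backslash(\Omega\times U)$ for a chamber $U$ of $H\cT$, which is connected and has finitely generated fundamental group.

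In particular every sheet is connected. Any two sheets are joined by a chain of seams, since $V$ comes from prefixes and we have glued along $E_0$. So $X$ is connected. It is a finite graph of spaces whose vertex spaces are copies of $H_U\backslash(\Omega\times U)$, so $\pi_1X$ is finitely generated.

The charts map the seams into the hyperplanes $gT_i$ with $\Gamma g\in V$, and these form a locally finite family. A geodesic of finite length in $X$ develops onto a bounded segment, which crosses only finitely many of them. So a terminal part of the geodesic stays in a single sheet. The sheets are complete, and hence the geodesic can be extended. Therefore $X$ is complete.

The developing map now identifies $X$ with $P\backslash\HH^n$, where $P\leq\Gamma$ is finitely generated and torsion-free. The germs of charts of $X$ are precisely the germs $\delta\kappa$, where $\delta\in\Gamma$ and $\kappa$ is a local inverse of $\HH^n\to P\backslash\HH^n$. Since $X$ has infinite volume, $P$ has infinite index.

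\emph{Step 3: a dichotomy for overgroups.}
Let $P\leq Q\leq\Gamma$. For a germ of a chart, define $f(\delta\kappa)=\delta Q\in\Gamma/Q$. This is well defined because two local inverses at the same point differ by an element of $P$. The function $f$ is $\Gamma$-equivariant and is unchanged by continuation of charts.

For $\Gamma g\in V$, $\varepsilon\in\Z/2$, $\omega\in\Omega$ and a chamber $U$ of $H\cT$, put
\[
F_{g,\varepsilon}(\omega,U)=f(g\lambda_{\omega,p}),\qquad p\in U,
\]
where the chart is taken on the sheet $\widehat X_{\Gamma g,\varepsilon}$. The value does not depend on $p$. The construction of $X$ gives three properties.
\begin{enumerate}[(F1)]
\item $F_{\gamma g,\varepsilon}=\gamma F_{g,\varepsilon}$ for $\gamma\in\Gamma$, and $F_{g,\varepsilon}(h\omega,hU)=ghg^{-1}F_{g,\varepsilon}(\omega,U)$ for $h\in H$.
\item If $U$ and $U'$ are adjacent along $hT_i$ and $\omega\notin hH_{T_i}\omega_0$, then $F_{g,\varepsilon}(\omega,U)=F_{g,\varepsilon}(\omega,U')$.
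\item If $\Gamma g$ and $\Gamma g\rho_i$ both lie in $V$, then there are chambers $U$ and $U'$ adjacent to $T_i$ such that $F_{g,\varepsilon}(\omega,U)=F_{g\rho_i,\varepsilon+1}(\omega,U')$ for all $\omega\in H_{T_i}\omega_0$.
\end{enumerate}
Indeed, (F2) holds because $X_0$ was not cut along the image of $\{\omega\}\times hT_i$, and (F3) records how charts continue across a seam.

Let $H$ act on $\Gamma/Q$ through $h\mapsto ghg^{-1}$. By (F1) and Proposition \ref{prop:action}(b), the map $F_{g,\varepsilon}(\cdot,U)$ is injective or constant. By (F1) and (a), the alternative depends only on the sheet. Call the sheet \emph{collapsed} if these maps are constant.

Suppose that the sheet is collapsed. By (c), the group $H_{T_i}$ is not transitive on $\Omega$, so (F2) shows that adjacent chambers give the same constant. Hence $F_{g,\varepsilon}$ takes a single value $y(g,\varepsilon)$. The orbit $H_{T_i}\omega_0$ is infinite, so (F3) shows that the neighbouring sheets are also collapsed, with
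\begin{equation}\label{eq:y}
y(g\rho_i,\varepsilon+1)=y(g,\varepsilon).
\end{equation}
Thus either all sheets are collapsed or none is.

\emph{Step 4: if all sheets are collapsed, then $Q=\Gamma$.}
Equation \eqref{eq:y} with $i=0$ shows that $y(g,\varepsilon)=y(g)$ is independent of $\varepsilon$. Let $\gamma$ be one of the chosen generators of $\Gamma$. Applying \eqref{eq:y} along the word for $\gamma$ gives $y(\gamma)=y(1)$, while (F1) gives $y(\gamma)=\gamma y(1)$. So $\Gamma$ fixes a point of $\Gamma/Q$, and $Q=\Gamma$.

\emph{Step 5: if no sheet is collapsed, then $[Q:P]$ is bounded.}
Choose $p_0\in\HH^n$ outside all the hyperplanes $gT_i$ with $\Gamma g\in V$. Let $\Phi$ be the set of germs of charts that send their base point to $p_0$. To $\delta\in\Gamma$ associate the germ $\delta\kappa$, where $\kappa$ is the local inverse through $\delta^{-1}p_0$. This identifies $\Gamma/P$ with $\Phi$, and it identifies $f|_\Phi$ with the projection $\Gamma/P\to\Gamma/Q$. So the fibres of $f|_\Phi$ have cardinality $[Q:P]$.

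Every element of $\Phi$ is a germ $g\lambda_{\omega,p}$ in the interior of some sheet $\widehat X_{v,\varepsilon}$, with $g\in v$ and $p=g^{-1}p_0$. Since $gh\lambda_{h^{-1}\omega,h^{-1}p}=g\lambda_{\omega,p}$, we may take $g$ from a fixed set of representatives of $v/H$. This set is finite, because $gHg^{-1}$ has finite index in $\Gamma$. Once $v$, $\varepsilon$ and $g$ are fixed, the germ is determined by $\omega$, and the value of $f$ is an injective function of $\omega$. Hence
\[
[Q:P]\leq D:=2\sum_{v\in V}|v/H| .
\]

This proves the first assertion. Now choose a proper subgroup $Q\geq P$ for which $[Q:P]$ is as large as possible. Then $Q$ is maximal in $\Gamma$. It contains $P$ with finite index, so it is finitely generated and has infinite index in $\Gamma$.
\end{proof}

\section{Corollaries of the main theorem}

We first combine Theorem \ref{thm:main} with what is known in low dimensions.

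\begin{corollary}\label{cor:dimension}
Let $n\geq2$. Let $\Gamma$ be a finite index subgroup of $\Op(n,1;\Z)$ or, if $n$ is even, any arithmetic lattice in $\Isom(\HH^n)$. Then $\Gamma$ has a finitely generated maximal subgroup of infinite index if and only if $n\geq4$.
\end{corollary}

\begin{proof}
For $n\leq3$, every finitely generated subgroup of $\Gamma$ is separable. This is due to Scott \cite{Scott} for $n=2$, and it follows from work of Agol and Wise for $n=3$ (see \cite{AFW}). A separable maximal subgroup has finite index.

Let $n\geq4$. Finite index subgroups of $\Op(n,1;\Z)$ are rational. If $n$ is even, every arithmetic lattice is conjugate to one of simplest type (see \cite{VS}). It lies in the commensurator of $\Op(q,\cO_k)$, which by \cite{Borel} is the group of $k$-points of the adjoint group $\mathrm{PO}(q)$. As $n+1$ is odd, $\mathrm{PO}(q)\cong\mathrm{SO}(q)$, so this commensurator is $\Op(q,k)$. In both cases Theorem \ref{thm:main} applies.
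\end{proof}

In topological terms, every arithmetic hyperbolic manifold of even dimension $n\geq4$ has a connected infinite-sheeted cover with finitely generated fundamental group and with no intermediate cover.

The subgroup $P$ also cannot be told apart from $\Gamma$ in any finite quotient.

\begin{corollary}\label{cor:dense}
Let $n\geq4$ and let $\Gamma<\Isom(\HH^n)$ be a rational lattice of simplest type. Then $\Gamma$ has a finitely generated torsion-free subgroup of infinite index that maps onto every finite quotient of $\Gamma$.
\end{corollary}

\begin{proof}
Take $P$ from Theorem \ref{thm:main}, and let $N$ be a finite index normal subgroup of $\Gamma$. Then $PN$ has finite index in $\Gamma$, so $P$ has infinite index in $PN$. By the theorem, $PN=\Gamma$.
\end{proof}

Finally, Proposition \ref{prop:action} makes no use of arithmeticity, and so it can be applied to other lattices.

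\begin{corollary}\label{cor:special}
Let $n\geq4$ and let $\Gamma<\Isom(\HH^n)$ be a cocompact lattice that is virtually compact special. Suppose that the stabiliser of some hyperplane acts cocompactly on it. Then a finite index subgroup of $\Gamma$ has a finitely generated maximal subgroup of infinite index.
\end{corollary}

\begin{proof}
By \cite{HW1} and \cite{Agol1}, some finite index subgroup $G_0$ is RFRS and has retractions. Let $S_1$ be the given hyperplane, and let $C\leq G_0$ be the subgroup that preserves both of its sides. By cocompactness, the elements $g\in G_0$ with $gS_1\cap S_1\neq\emptyset$ form finitely many double cosets $CgC$. Since $C$ is separable, some finite index subgroup $G_1\geq C$ avoids all of them except $C$ itself. Then $S_1$ projects to a closed, embedded, two-sided hypersurface of $G_1\backslash\HH^n$. So distinct $G_1$-translates of $S_1$ are at positive distance from each other.

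Choose $g\in G_1\setminus C$ and put $S_2=gS_1$. By separability there is a finite index subgroup $G\leq G_1$ that contains $C$ but not $g$. Then $\{S_1,S_2\}$ is a wall system for $G$. Apply Proposition \ref{prop:action} with $\cT=\emptyset$, so that the only chamber is $\HH^n$. By (b), a finite index subgroup $H$ acts primitively on an infinite set with finitely generated point stabilisers. These stabilisers are maximal subgroups of infinite index in $H$.
\end{proof}

Cocompact reflection groups satisfy the hypotheses of Corollary \ref{cor:special}: they are virtually compact special by \cite{HW2}, and any mirror can serve as the hyperplane.

\begin{thebibliography}{99}

\bibitem{Agol1} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008), 269--284.

\bibitem{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, EMS Series of Lectures in Mathematics, 2015.

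\bibitem{Bass} H. Bass, \emph{Covering theory for graphs of groups}, J. Pure Appl. Algebra \textbf{89} (1993), 3--47.

\bibitem{BHW} N. Bergeron, F. Haglund and D. T. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. \textbf{83} (2011), 431--448.

\bibitem{BNS} R. Bieri, W. D. Neumann and R. Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. \textbf{90} (1987), 451--477.

\bibitem{Borel} A. Borel, \emph{Density and maximality of arithmetic subgroups}, J. Reine Angew. Math. \textbf{224} (1966), 78--89.

\bibitem{Bowditch} B. H. Bowditch, \emph{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. \textbf{113} (1993), 245--317.

\bibitem{CL} M. Casals-Ruiz and J. Lopez de Gamiz Zearra, \emph{On finitely generated normal subgroups of right-angled Artin groups and graph products of groups}, arXiv:2206.12182.

\bibitem{Gaboriau} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES \textbf{95} (2002), 93--150.

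\bibitem{GGS} T. Gelander, Y. Glasner and G. Soifer, \emph{Maximal subgroups of countable groups, a survey}, in: Dynamics, Geometry, Number Theory: The Impact of Margulis on Modern Mathematics, University of Chicago Press, 2022.

\bibitem{GSS} Y. Glasner, J. Souto and P. Storm, \emph{Finitely generated subgroups of lattices in $\mathrm{PSL}_2\mathbb C$}, Proc. Amer. Math. Soc. \textbf{138} (2010), 2667--2676.

\bibitem{HW1} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem{HW2} F. Haglund and D. T. Wise, \emph{Coxeter groups are virtually special}, Adv. Math. \textbf{224} (2010), 1890--1903.

\bibitem{Kaz} I. Kazachkov, \emph{The membership problem for right-angled Artin groups and mapping class groups}, arXiv:2611.37215.

\bibitem{Kielak} D. Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. \textbf{33} (2020), 451--486.

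\bibitem{Long} D. D. Long, \emph{Engulfing and subgroup separability for hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{308} (1988), 849--859.

\bibitem{Luck} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{MS} G. A. Margulis and G. A. Soifer, \emph{Maximal subgroups of infinite index in finitely generated linear groups}, J. Algebra \textbf{69} (1981), 1--23.

\bibitem{Millson} J. J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. \textbf{104} (1976), 235--247.

\bibitem{NW} G. A. Niblo and D. T. Wise, \emph{The engulfing property for 3-manifolds}, Geom. Topol. Monogr. \textbf{1} (1998), 413--418.

\bibitem{RW} J. H. Rubinstein and S. Wang, \emph{$\pi_1$-injective surfaces in graph manifolds}, Comment. Math. Helv. \textbf{73} (1998), 499--515.

\bibitem{Scott} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. \textbf{17} (1978), 555--565; correction, \textbf{32} (1985), 217--220.

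\bibitem{SV} G. A. Soifer and T. N. Venkataramana, \emph{Finitely generated profinitely dense free groups in higher rank semi-simple groups}, Transform. Groups \textbf{5} (2000), 93--100.

\bibitem{Sun1} H. Sun, \emph{Non-LERFness of arithmetic hyperbolic manifold groups and mixed 3-manifold groups}, Duke Math. J. \textbf{168} (2019), 655--696.

\bibitem{Sun2} H. Sun, \emph{Geometrically finite amalgamations of hyperbolic 3-manifold groups are not LERF}, Proc. Lond. Math. Soc. \textbf{118} (2019), 257--283.

\bibitem{VS} E. B. Vinberg and O. V. Shvartsman, \emph{Discrete groups of motions of spaces of constant curvature}, in: Geometry II, Encyclopaedia Math. Sci. \textbf{29}, Springer, 1993.

\end{thebibliography}

\end{document}
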